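\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\dv}{div}
\def\Rr{\mathbb R}
\def\PP{\mathbb P}
\def\cL{\mathcal L}
\def\cM{\mathcal M}
\def\cO{\mathcal O}
\def\sS{\mathsf S}
\def\sH{\mathsf H}
\def\na{\nabla}
\def\p{\partial}
\def\eps{\varepsilon}
\def\ld{\lambda}
\def\La{\Lambda}
\def\wt{\widetilde}

\title[Blow-up from stably stratified data]{Finite time blow-up from stably stratified data for the incompressible porous media equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The incompressible porous media equation describes a fluid of variable density moving by Darcy's law, under gravity and without surface tension. It is the smooth counterpart of the Muskat problem. We prove that smooth solutions in the plane can become singular in finite time, with no force and no boundary. This can happen even when the initial density decreases strictly with height, so that every level curve satisfies the Rayleigh-Taylor condition. In fact, every smooth datum can be changed by an arbitrarily small amount in $C^\alpha$, $\alpha<1$, into a smooth datum that blows up in an arbitrarily short time, and uniformly stable stratification is preserved by the change. The proof runs backward from the singular time and uses only a one-sided bound on the Hessian of the pressure.
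\end{abstract}

\maketitle

\section{Introduction}

A basic question about flows in porous media is whether capillarity can be left out of the model. For two homogeneous fluids separated by a sharp interface, the answer for short times is given by the Rayleigh-Taylor condition. Under this condition the Muskat problem without surface tension is well posed \cite{NP}, and Flynn and Nguyen \cite{FN} showed that it is the limit of the problem with surface tension for all subcritical data. The condition need not persist, however. A stable interface can overturn \cite{CCFGL} and then lose its smoothness \cite{CCFG}.

One might blame this singularity on the sharpness of the interface. Once the interface has overturned, disturbances grow at a rate proportional to their frequency, and the model is ill posed. If the density varies smoothly, the growth rates are bounded and the Cauchy problem is well posed without any sign condition. This leaves two questions about Darcy flow without capillarity.
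\begin{itemize}
\item[(i)] Can a smooth density become singular in finite time?
\item[(ii)] Can this happen if the initial density is stably stratified?
\end{itemize}
In this paper we show that the answer to both is yes.

\subsection{The incompressible porous media equation}
Let $e=(0,1)$. The density $\rho$, velocity $u$ and pressure $p$ obey
\begin{equation}\label{IPM}
\p_t\rho+u\cdot\na\rho=0,\qquad u+\na p=-\rho e,\qquad \dv u=0\qquad\text{in }\Rr^2 .
\end{equation}
When $\rho$ takes two values, this is the Muskat problem with equal viscosities and no surface tension. By a \emph{smooth density} we mean a function
\[
\rho=\beta x_2+\varrho,\qquad \beta\in\Rr,\qquad \varrho\in H^\infty=\bigcap_{m\ge0}H^m(\Rr^2),
\]
and we put $\|\rho\|_m=|\beta|+\|\varrho\|_{H^m}$. Its velocity is $u=-\PP(\varrho e)$, where $\PP$ is the Leray projector. Every smooth density launches a unique smooth solution with the same $\beta$, and this solution can be continued as long as $\|\rho\|_4$ stays bounded. This is the standard energy method, see \cite{CGO}; the term $\beta u_2$ is of order zero.

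For question (i) we refer to Kiselev and Yao \cite{KY}, who proved growth of derivatives in infinite time. Blow-up is known for certain solutions of infinite energy \cite{CCGO} and for Lipschitz solutions in domains with a corner \cite{Dem}. C\'ordoba and Mart\'inez-Zoroa \cite{CMZ} obtained blow-up from smooth data with a source term that is smooth in space, and the source was made smooth in time in \cite{ABC}. In the stable regime, small and sufficiently regular perturbations of $\rho=-x_2$ are global \cite{Elg,CCL}, while the problem is ill posed in $H^2$ \cite{BCM}. Rough weak solutions are far from unique, in both the stable and unstable regimes \cite{FS,LM}.

\subsection{Main result}

\begin{theo}\label{main}
Let $\rho_*$ be any smooth density, and let $\alpha\in(0,1)$ and $\eps>0$. There exist $T\in(0,\eps)$ and a smooth solution $\rho=\beta x_2+\varrho$ of \eqref{IPM} on $[0,T)$ with the following properties.

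(i) The initial datum satisfies $\rho(0)-\rho_*\in H^\infty$ and
\begin{equation}\label{close}
\|\rho(0)-\rho_*\|_{L^2\cap C^\alpha}\le\eps,\qquad \p_2\rho(0)\le\p_2\rho_*+\eps\quad\text{on }\Rr^2 .
\end{equation}

(ii) The solution blows up at time $T$:
\[
\limsup_{t\to T}\,(T-t)^{7/5}\|\na\rho(t)\|_{L^\infty}>0 .
\]

(iii) On $[0,T)$, $\varrho$ is bounded in $L^2\cap C^{\alpha'}$ for every $\alpha'<1$, and $\na^2p$ is bounded from above.
\end{theo}

The choice $\rho_*=0$ gives blow-up of a smooth unforced solution of finite energy. The choice $\rho_*=-x_2$ gives blow-up from a smooth datum with $\p_2\rho(0)\le-1+\eps$ everywhere. The level curves of this datum are graphs, each with the heavier fluid below it.

The proof uses the symmetry $\rho(t)\mapsto-\rho(T-t)$ of \eqref{IPM}. We construct a solution whose datum at $t=0$ is not Lipschitz but which is smooth for $t>0$. The datum is a sum of nested oscillating layers, and each layer damps the next one by a factor smaller than any power of its frequency. The difficulty is that the gradients are very large, so that Gr\"onwall's lemma loses more than the damping gains. We avoid this loss by keeping $\na^2p$ bounded from below. Under this one condition, all estimates are polynomial in the size of the solution.

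\begin{rema}
A lower bound on $\na^2p$ is the analogue of the Rayleigh-Taylor condition for smooth densities. Indeed, across a Muskat interface $\Sigma$ with normal $n$, the singular part of $\na^2p$ is a positive multiple of $\mathrm{RT}\;n\otimes n\,\delta_\Sigma$, where $\mathrm{RT}$ is the function in \cite{FN}. Step 2 in the proof of Proposition \ref{apriori} shows that $\na\rho$ cannot blow up while such a bound holds.
\end{rema}

\begin{rema}
The scaling $\varrho\mapsto r\varrho(t,x/r)$ preserves \eqref{IPM} and $\beta$. Hence the perturbation of $-x_2$ in Theorem \ref{main} can be made arbitrarily small in $H^s$ for any $0\le s<2$. The smallness assumption in \cite{Elg} therefore cannot be replaced by smallness in such a space, even for smooth and stably stratified data.
\end{rema}

\begin{rema}
Every Muskat datum $1_{\{x_2<\eta(x_1)\}}$ is a limit in $L^1_{loc}$ of smooth densities with $\sup\p_2\rho<0$: mollify, cut off on a large scale, and add a small multiple of $-x_2$. By Theorem \ref{main}, these densities can be chosen with lifespans tending to zero. The theorem does not address singularities of the sharp interface itself, for which see \cite{CCFG,Zla}.
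\end{rema}

\begin{rema}
Several ideas come from earlier work. Nested layers, each rotated and amplified by the previous one, are due to \cite{CMZ}, and Lemma \ref{damp} is that mechanism run backward. The use of a lopsided profile to keep $\na^2p$ bounded on one side is borrowed from the construction of singular Euler flows in \cite{OAI}; one-sided bounds on $\na^2p$ go back to Brenier \cite{Bre}. The energy in Section \ref{sec:apriori} is suggested by Otto's gradient flow \cite{Otto}. The wave equations of Section \ref{sec:waves} are in the spirit of \cite{LH}, and the passage from approximate to exact solutions follows \cite{Gre}. The preprints \cite{ABC,OAI} are cited from memory, and no result from them is used.

The subject has moved quickly in 2026, and concurrent work unknown to us may overlap with the case $\rho_*=0$. We know of no earlier blow-up result for smooth, stably stratified data.
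\end{rema}

Section \ref{sec:prelim} fixes notation and describes plane waves. Section \ref{sec:apriori} contains the polynomial estimates. In Section \ref{sec:layer} we add one layer to a given solution, and in Section \ref{sec:proof} we prove Theorem \ref{main}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
We write $(\na u)_{ij}=\p_ju_i$, $a\otimes b=ab^T$ and $a^\perp=(-a_2,a_1)$. Matrices carry the operator norm, and $r_\pm=\max(\pm r,0)$. For $\eta\ne0$, $P_\eta$ is the orthogonal projection onto $\Rr\eta^\perp$. Given a solution, $D_t=\p_t+u\cdot\na$ and $\Phi_t$ is the flow of $u$. We call $\Phi_t(0)$ the \emph{central trajectory}. The linearized operator is
\[
\cL f=D_tf-\na\rho\cdot\PP(fe).
\]
Differentiating Darcy's law gives
\begin{equation}\label{hess}
\na^2p=-\na u-e\otimes\na\rho .
\end{equation}
All solutions below are defined on intervals $[0,T]$ with $T\le1$.

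\subsection{Profiles and controlled solutions}
Fix $\chi\in C_c^\infty(B_1)$ with $0\le\chi\le1$ and $\chi=1$ near $0$. Fix an even $h\in C_c^\infty(-1,1)$ with $0\le h\le1=h(0)$. For $\La\ge2$, let $\bar h\le 1/(\pi\La)$ be the average of $h(\La\theta)$ over $[-\pi,\pi]$. Let $S$ be the odd $2\pi$-periodic function with $S'(\theta)=(h(\La\theta)-\bar h)/(1-\bar h)$ on $[-\pi,\pi]$. Then
\begin{equation}\label{saw}
S'(0)=1,\qquad -\La^{-1}\le S'\le1,\qquad |S^{(m)}|\le C(m)\La^m .
\end{equation}
Our layers have the form
\begin{equation}\label{layer}
w(x)=k^{-1}\chi(x/\ell)\,S(kG_0\cdot x),\qquad k^{-1}\le\ell\le1,\qquad G_0\in\Rr^2,\quad |G_0|\le\La .
\end{equation}
They satisfy $\|w\|_{H^m}\le c_m'(k\La^2)^m$ for $m\ge1$, with absolute constants $c_m'$. We fix $\rho_*$ and set $c_m=c_m'+\|\rho_*\|_m$.

\begin{defi}
Let $K\ge1$ and $\La\ge2$. A smooth solution on $[0,T]$ is \emph{$(K,\La)$-controlled} if
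\[
\na^2p\ge-K\,\mathrm{Id},\qquad \sup_t\|\rho(t)\|_4\le\La,\qquad \|\rho(0)\|_m\le c_m\La^m\quad\forall m\ge1 .
\]
\end{defi}

This property is preserved when $K$ or $\La$ is increased or $T$ is decreased. We write $X\preceq Y$ if $X\le\La^CY$, where $C$ depends only on $K$, on the sequence $(c_m)$, and on the orders of the derivatives and expansions involved.

\subsection{Plane waves}\label{sec:waves}
A plane wave with density gradient $G\neq0$ has velocity gradient and pressure Hessian
\[
\sS(G)=-(P_Ge)\otimes G,\qquad \sH(G)=-\sS(G)-e\otimes G=-(G\cdot e)\frac{G\otimes G}{|G|^2}.
\]
These maps are odd, homogeneous of degree one and Lipschitz.

Given a solution and a vector $G_0\ne0$, define
\begin{equation}\label{phase}
\phi=G_0\cdot\Phi_t^{-1},\qquad \eta=\na\phi,\qquad \sigma=\na\rho\cdot P_\eta e,\qquad D_tb=\sigma b,\quad b|_{t=0}=1 .
\end{equation}
Then $D_t\phi=0$ and $D_t\eta=-(\na u)^T\eta$. The \emph{wave issued from $G_0$} is the vector $G(t)=(b\eta)(t,\Phi_t(0))$. Along the central trajectory it solves
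\begin{equation}\label{ode}
\dot G=-(\na u)^TG+(\na\rho\cdot P_Ge)\,G .
\end{equation}
We measure angles from the downward direction, setting
\[
\nu(\omega)=(-\sin\omega,-\cos\omega),\qquad \nu'(\omega)=(-\cos\omega,\sin\omega),\qquad G=|G|\,\nu(\omega).
\]
Since $\na u$ is traceless, $-\nu\cdot(\na u)\nu=\nu'\cdot(\na u)\nu'$. Thus \eqref{ode} and \eqref{hess} give
\begin{equation}\label{polar}
\dot\omega=-\nu\cdot(\na u)\nu',\qquad \frac{d}{dt}\log|G|=-\nu'\cdot(\na^2p)\nu' .
\end{equation}
In particular,
\begin{equation}\label{nogrowth}
\na^2p\ge-K\,\mathrm{Id}\quad\Longrightarrow\quad |G(t)|\le e^K|G(s)|\quad\text{for } s\le t .
\end{equation}
Finally, $P_{\nu(\omega_1)}e=\sin\omega_1\,\nu'(\omega_1)$ and $\nu(\omega)\cdot\nu'(\omega_1)=\sin(\omega-\omega_1)$. Hence for $G_1=A\nu(\omega_1)$ with $A\in\Rr\setminus\{0\}$, and with $\nu=\nu(\omega)$,
\begin{equation}\label{rates}
-\nu\cdot\sS(G_1)\nu'=-A\sin\omega_1\sin^2(\omega-\omega_1),\qquad
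\nu'\cdot\sH(G_1)\nu'=A\cos\omega_1\sin^2(\omega-\omega_1).
\end{equation}

\section{Uniform {\it a priori} estimates}\label{sec:apriori}

\begin{prop}\label{apriori}
Let $\rho$ be a smooth solution on $[0,T]$ with $\na^2p\ge-K\,\mathrm{Id}$, and let $f\in C^1([0,T];H^\infty)$. Then
\begin{equation}\label{L2}
\sup_t\|f\|_{L^2}\le C(K)\Big(1+\sup_t\|\na\rho\|_{L^\infty}\Big)\Big(\|f(0)\|_{L^2}+\sup_t\|\cL f\|_{L^2}\Big).
\end{equation}
If $\rho$ is $(K,\La)$-controlled, then for every $m$,
\begin{gather}
\sup_t\Big(\|\rho\|_m+\|\na\Phi_t\|_{C^m}+\|\na(\Phi_t^{-1})\|_{C^m}\Big)\preceq1,\label{poly}\\
\sup_t\|f\|_{H^m}\preceq\|f(0)\|_{H^m}+\sup_t\|\cL f\|_{H^m}.\label{Hm}
\end{gather}
\end{prop}

\begin{proof}
{\bf Step 1.} Let $v=-\PP(fe)$, and let $\xi$ solve
\[
D_t\xi-(\na u)\xi=v,\qquad \xi(0)=0 .
\]
Taking the divergence gives $D_t\dv\xi=0$, so $\xi$ is divergence free. Since $D_t\na\rho=-(\na u)^T\na\rho$, the function $g=f+\xi\cdot\na\rho$ satisfies $D_tg=\cL f$. Hence $\|g\|_{L^2}\le\|f(0)\|_{L^2}+\sup_t\|\cL f\|_{L^2}$. By \eqref{hess},
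\[
\frac12\frac d{dt}\|\xi\|_{L^2}^2=\int\xi\cdot(\na u)\xi-\int f\xi_2=-\int\xi\cdot(\na^2p)\xi-\int g\xi_2\le K\|\xi\|_{L^2}^2+\|g\|_{L^2}\|\xi\|_{L^2}.
\]
Thus $\|\xi\|_{L^2}\le e^K\sup_t\|g\|_{L^2}$, and \eqref{L2} follows from $f=g-\xi\cdot\na\rho$.

{\bf Step 2.} Now let $\rho$ be controlled. The vector fields $X_i=(\p_i\Phi_t)\circ\Phi_t^{-1}$ satisfy
\[
D_tX_i=(\na u)X_i=-(\na^2p)X_i-(X_i\cdot\na\rho)e,\qquad X_i\cdot\na\rho=\p_i\rho(0)\circ\Phi_t^{-1}.
\]
Therefore $|X_i|\le e^K(1+\|\na\rho(0)\|_{L^\infty})\preceq1$. Since $\det\na\Phi_t=1$, the inverse of $\na\Phi_t$ obeys the same bound.

A derivative of order $j$ of $\na\Phi_t$ solves a linear ordinary differential equation whose propagator is $\na\Phi_t(\na\Phi_s)^{-1}$. Its source is a polynomial in lower derivatives of $\na\Phi_t$ and in derivatives of $u$ of order at most $j+1$. By induction,
\begin{equation}\label{flow}
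\sup_t\|u\|_{C^{j+1}}\preceq1\quad\Longrightarrow\quad\|\na\Phi_t\|_{C^j}+\|\na(\Phi_t^{-1})\|_{C^j}\preceq1 .
\end{equation}
As $H^4\subset C^2$, this applies with $j=1$ and gives $\|X_i\|_{C^1}\preceq1$.

{\bf Step 3.} For $I=(i_1,\dots,i_m)\in\{1,2\}^m$, put $f_I=\na^mf(X_{i_1},\dots,X_{i_m})$. By Step 2, $|f_I|\preceq|\na^mf|\preceq\sum_I|f_I|$. When we compute $D_tf_I$, the terms containing $\na u\,\na^mf$ cancel against those containing $D_tX_i$. This leaves
\begin{equation}\label{fI}
D_tf_I=(D_tf)_I-\sum_{j=2}^m\na^ju*\na^{m+1-j}f ,
\end{equation}
where $*$ denotes a bilinear expression whose coefficients are $\preceq1$ in $L^\infty$. Calder\'on's commutator estimate \cite{Cal} states that $\|[a,\PP]\p_iF\|_{L^2}\le C\|\na a\|_{L^\infty}\|F\|_{L^2}$. It gives
\begin{equation}\label{comm}
\|(\PP(fe))_I-\PP(f_Ie)\|_{L^2}\preceq\|f\|_{H^{m-1}} .
\end{equation}

Apply \eqref{fI} to $f=\rho$ with $m\ge5$. Here $D_t\rho=0$, $\rho_I=\varrho_I$, and the term $j=m$ is exactly $u_I\cdot\na\rho$. In the other terms both factors have order at most $m-1$, and their product is bounded in $L^2$ by $C\|\rho\|_{m-1}^2$ by Sobolev's inequality. Together with \eqref{comm} this gives
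\[
\|\cL\varrho_I\|_{L^2}\preceq\|\rho\|_{m-1}+\|\rho\|_{m-1}^2 .
\]
By \eqref{L2} and induction on $m$, we get $\sup_t\|\rho\|_m\preceq1$. Then \eqref{flow} completes the proof of \eqref{poly}.

For general $f$ and $m\ge1$, insert $D_tf=\cL f+\na\rho\cdot\PP(fe)$ into \eqref{fI} and use \eqref{poly} and \eqref{comm}. This gives $\|\cL f_I\|_{L^2}\preceq\|\cL f\|_{H^m}+\|f\|_{H^{m-1}}$. Now \eqref{Hm} follows from \eqref{L2} by induction on $m$.
\end{proof}

\section{Adding one layer}\label{sec:layer}

\begin{prop}\label{add}
Let $K\ge1$. There are constants $\La_0$ and $C_*\le C_4\le C_5\le\cdots$, depending only on $K$ and $(c_m)$, with the following property.

Let $\rho$ be $(K,\La)$-controlled on $[0,T]$, with $\La\ge\La_0$. Let $1\le|G_0|\le\La^{1/2}$, and assume that the wave $G$ issued from $G_0$ satisfies $G(t)\cdot e\le K$ on $[0,T]$. Let $w$ be given by \eqref{layer} with $\ell=\La^{-C_*}$ and $k\ge\La^{C_4}$.

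Then the solution $\rho^\sharp$ with datum $\rho(0)+w$ exists on $[0,T]$ and is $(2K+1,k^4)$-controlled. For all $t\in[0,T]$,
\begin{gather}
\na^2p^\sharp\ge\na^2p-\big((G\cdot e)_++\La^{-1/3}\big)\mathrm{Id},\qquad
\p_2\rho^\sharp\ge\p_2\rho-(G\cdot e)_--\La^{-1/3},\label{A1}\\
\|\rho^\sharp-\rho\|_{L^2\cap L^\infty}\le k^{-1/2},\qquad\|\na(\rho^\sharp-\rho)\|_{L^\infty}\le\La .\label{A2}
\end{gather}
If $x(t)$ and $x^\sharp(t)$ are the central trajectories of $\rho$ and $\rho^\sharp$, then
\begin{equation}\label{A3}
|\na\rho^\sharp(x^\sharp)-\na\rho(x)-G|+|\na u^\sharp(x^\sharp)-\na u(x)-\sS(G)|\le\La^{-1}.
\end{equation}
Finally, if $N\ge4$ and $k\ge\La^{C_N}$, then
\begin{equation}\label{A4}
\|\rho^\sharp(t)-\rho(t)\|_{H^N}\le k^N|G(t)|+k^{-1}.
\end{equation}
\end{prop}

Note that $\rho^\sharp$ does not depend on $N$. Interpolating in \eqref{A2}, we also obtain
\begin{equation}\label{holder}
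\|\rho^\sharp-\rho\|_{L^2\cap C^{\alpha'}}\le C\La\,k^{-(1-\alpha')/2}\qquad\forall\alpha'\in(0,1).
\end{equation}

\begin{proof}
Fix $N\ge4$. We use an expansion of order $M\ge6$, which will be chosen in Step 4 in terms of $N$, $K$ and $(c_m)$ only. The constant $C_N$ is chosen last, so that every factor $\La^C$ that occurs is smaller than $k^{1/4}$.

{\bf Step 1. The size of the packet.} Let $\phi,\eta,\sigma,b$ be as in \eqref{phase}. By \eqref{poly}, the quantities $|\eta|$ and $|\eta|^{-1}$ are $\preceq1$, and so are all space derivatives of $\eta$, $\sigma$ and $\log b$. By \eqref{nogrowth}, $|G(t)|\le e^K\La^{1/2}$. Hence we can choose $C_*$, independently of $N$ and $M$, so that the set $\mathcal B_t=\Phi_t(B_\ell)$ has diameter at most $1$ and
\begin{equation}\label{packet}
|b\eta-G(t)|\le\La^{-2},\qquad |G(t)|\preceq b\preceq|G(t)|\qquad\text{on }\mathcal B_t .
\end{equation}

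{\bf Step 2. The profiles.} Let $\cM$ be the class of functions of $(t,x)$ all of whose $H^m$ norms are $\preceq1$, uniformly in $t$. Let $\cO$ be the class of functions of $(t,x,\theta)$ that are $2\pi$-periodic with zero mean in $\theta$, are supported in $x\in\mathcal B_t$, and have all derivatives in $(x,\theta)$ bounded by $\preceq|G(t)|$. Then
\[
\cM\cdot\cM\subset\cM,\qquad \cM\cdot\cO\subset\cO,\qquad \cO\cdot\cO\subset\cM+\cO .
\]
We write $\bar F$ for the mean of $F$ in $\theta$, and $\wt F=F-\bar F$.

We look for profiles $R_j\in\cM+\cO$ and $\Psi_j\in\cO$, for $1\le j\le M$. Terms with index $j\le0$ are zero. Given $R_1,\dots,R_j$, define $\Psi_j$ and $U_j$ by
\begin{gather}
|\eta|^2\p_\theta^2\Psi_j=-\eta_1\p_\theta\wt R_j-\p_1\wt R_{j-1}-(2\eta\cdot\na+\dv\eta)\p_\theta\Psi_{j-1}-\Delta\Psi_{j-2},\label{psi}\\
U_j=-\PP(\bar R_je)+\eta^\perp\p_\theta\Psi_j+\na^\perp\Psi_{j-1}.\notag
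\end{gather}
Since $\eta_1\eta^\perp/|\eta|^2=P_\eta e$, we have
\begin{equation}\label{U}
U_j=-\PP(\bar R_je)-\wt R_jP_\eta e+W_j,
\end{equation}
where $W_1=0$ and $W_j\in\cO$ depends only on $R_1,\dots,R_{j-1}$. The profiles are required to solve
\begin{equation}\label{R}
D_tR_j+U_j\cdot\na\rho=-F_j,\qquad F_j=\sum_{i=1}^{j-1}U_i\cdot\na R_{j-i}+\sum_{i=2}^j(U_i\cdot\eta)\,\p_\theta R_{j+1-i}.
\end{equation}
For $j=1$ we take
\[
R_1=b\,\chi(\Phi_t^{-1}(x)/\ell)\,S(\theta).
\]
This belongs to $\cO$, solves \eqref{R}, and gives $U_1\cdot\eta=0$.

For $j\ge2$ we impose $R_j(0)=0$. By \eqref{U}, the only part of $F_j$ that involves $R_j$ is $-(\PP(\bar R_je)\cdot\eta)\,\p_\theta R_1$, which has zero mean in $\theta$. So \eqref{R} splits into two equations that can be solved in turn:
\[
\cL\bar R_j=-\bar F_j,\qquad (D_t-\sigma)\wt R_j=-\wt F_j-W_j\cdot\na\rho .
\]
In the first equation the source is known and lies in $\cM$, so $\bar R_j\in\cM$ by \eqref{Hm}. The source $Q$ of the second equation is then known and lies in $\cO$, and
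\[
\wt R_j(t,\Phi_t(a),\theta)=\int_0^t\frac{b(t,\Phi_t(a))}{b(s,\Phi_s(a))}\,Q(s,\Phi_s(a),\theta)\,ds .
\]
By Step 1, the quotient and all its derivatives in $a\in B_\ell$ are $\preceq|G(t)|/|G(s)|$. Hence $\wt R_j\in\cO$.

{\bf Step 3. The approximate solution.} Evaluate all profiles at $\theta=k\phi$, and set
\[
\rho^a=\rho+\sum_{j=1}^Mk^{-j}R_j,\qquad u^a=u-\PP\big((\rho^a-\rho)e\big).
\]
Then $\rho^a(0)=\rho(0)+w$. Since $\bar R_1=0$,
\begin{equation}\label{size}
\|\rho^a-\rho\|_{L^2\cap L^\infty}\preceq k^{-1},\qquad \|\rho^a(t)-\rho(t)\|_{H^m}\preceq k^{m-1}|G(t)|+k^{-2}.
\end{equation}

Put $\wt\rho=\sum k^{-j}\wt R_j$ and $\wt\psi=\sum k^{-j-1}\Psi_j$. By \eqref{psi}, all terms of order $k^{1-j}$ with $j\le M$ cancel in $r=\Delta\wt\psi+\p_1\wt\rho$. Thus $\|r\|_{H^2}\preceq k^{2-M}$. Moreover $r$ has zero integral and is supported in $\mathcal B_t$, so $\|\na\Delta^{-1}r\|_{H^3}\le C\|r\|_{H^2}$ by Poincar\'e's inequality. Since $-\PP(\wt\rho e)=\na^\perp(\wt\psi-\Delta^{-1}r)$, we obtain
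\begin{equation}\label{vel}
\Big\|u^a-u-\sum_{j=1}^Mk^{-j}U_j\Big\|_{H^3}\preceq k^{2-M}.
\end{equation}
Now replace $u^a$ by $u+\sum k^{-j}U_j$ in $\mathcal R=\p_t\rho^a+u^a\cdot\na\rho^a$. Because $D_t\phi=0$ and $U_1\cdot\eta=0$, the coefficient of $k^{-j}$ vanishes for $j\le M$ by \eqref{R}. With \eqref{vel} and $\|\na\rho^a\|_{L^\infty}\preceq1$, this gives
\begin{equation}\label{res}
\|\mathcal R\|_{L^2}\preceq k^{2-M}.
\end{equation}

{\bf Step 4. The exact solution.} Let $f=\rho^\sharp-\rho^a$, so that $f(0)=0$. Consider any interval $[0,T']\subset[0,T]$ on which $\rho^\sharp$ exists and
\begin{equation}\label{boot}
\|f\|_{H^4}\le k^{-3}.
\end{equation}
Put $s=\chi(\Phi_t^{-1}/\ell)\,S'(k\phi)$, which takes values in $[-\La^{-1},1]$ by \eqref{saw}. Up to errors $\preceq k^{-1}$ in $L^\infty$, we have $\na(\rho^\sharp-\rho)=s\,b\eta$ and $\na(u^\sharp-u)=s\,\sS(b\eta)$. By \eqref{packet}, for $\La_0$ large,
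\begin{equation}\label{grad}
|\na\rho^\sharp-\na\rho-sG|+|\na u^\sharp-\na u-s\,\sS(G)|\le\tfrac12\La^{-1}\qquad\text{on }\Rr^2 .
\end{equation}
By \eqref{hess}, $\na^2p^\sharp$ differs from $\na^2p+s\,\sH(G)$ by at most $\La^{-1}$. Moreover,
\[
s\,\sH(G)\ge-\big((G\cdot e)_++|G|/\La\big)\mathrm{Id},\qquad s\,G\cdot e\ge-(G\cdot e)_--|G|/\La .
\]
As $|G|\le e^K\La^{1/2}$, this proves \eqref{A1} on $[0,T']$. The bounds \eqref{A2} follow from \eqref{size} and \eqref{grad}. We also have $\|\rho^\sharp\|_4\le k^4$ by \eqref{size}, and
\[
\|\rho^\sharp(0)\|_m\le c_m\La^m+c_m'(k\La^2)^m\le c_mk^{4m}.
\]
So $\rho^\sharp$ is $(2K+1,k^4)$-controlled on $[0,T']$. Applying \eqref{poly} to $\rho^\sharp$ and using \eqref{size}, we get $\|f\|_{H^{N+1}}\le k^B$. The exponent $B$ depends only on $N$, $K$ and $(c_m)$, and not on $M$.

Let $\cL^\sharp$ be the linearized operator at $\rho^\sharp$. Subtracting the equations gives
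\[
\cL^\sharp f=-\PP(fe)\cdot\na f-\mathcal R .
\]
Since $\|\na\rho^\sharp\|_{L^\infty}\le C\La$, the estimates \eqref{L2}, \eqref{boot} and \eqref{res} yield
\[
\sup_t\|f\|_{L^2}\preceq k^{-3}\sup_t\|f\|_{L^2}+k^{2-M},\qquad\text{hence}\qquad\sup_t\|f\|_{L^2}\le k^{3-M}.
\]
Choose $M\ge3+(N+1)(B+4)$. By interpolation, $\|f\|_{H^N}\le k^{-4}$ on $[0,T']$, which improves \eqref{boot}. By continuity and the continuation criterion, we can take $T'=T$. The bound on $\|f\|_{H^N}$ and \eqref{size} give \eqref{A4}.

{\bf Step 5. The central trajectory.} The label $a(t)=\Phi_t^{-1}(x^\sharp(t))$ satisfies $\dot a=\na(\Phi_t^{-1})(u^\sharp-u)$ and $a(0)=0$. So $|a|+|x^\sharp-x|\preceq k^{-1}$. Since $U_1\cdot\eta=0$, we have the better bound
\[
\Big|\frac d{dt}\phi(t,x^\sharp(t))\Big|=|(u^\sharp-u)\cdot\eta|\preceq k^{-2}.
\]
Thus $|k\phi(t,x^\sharp)|\preceq k^{-1}$, and therefore $|s(t,x^\sharp)-1|\preceq k^{-1}$. Evaluating \eqref{grad} at $x^\sharp$ and using \eqref{poly}, we obtain \eqref{A3}.
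\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

Until the last paragraph we work in reversed time, so the aim is to arrive near $-\rho_*$ at time $T$. We may assume $\eps\le1$. For $\ld\ge2$, set
\[
G_\ld=\ld^7\nu(-1/\ld),\qquad t_\ld=2\ld^{-5}.
\]
The vector $G_\ld$ is long and points almost straight down. We say that a solution on $[0,T]$ \emph{carries a $\ld$-layer} if $T\ge t_\ld$ and, along its central trajectory,
\begin{equation}\label{carry}
|\na\rho-G_\ld|+|\na u-\sS(G_\ld)|\le\ld^3\qquad\text{for }0\le t\le t_\ld .
\end{equation}
Lemma \ref{damp} shows that such a layer damps the next one. Proposition \ref{first} provides the first layer, and Proposition \ref{induct} provides the others.

\begin{lemm}\label{damp}
Let $\rho$ carry a $\ld$-layer, with $\ld$ larger than an absolute constant, and let $\na^2p\ge-K\,\mathrm{Id}$ on $[0,T]$. Let $G$ be the wave issued from $G_{\ld^8}$, and put $\gamma=e^K\ld^{56}e^{-\ld/2}$. Then $G\cdot e\le\gamma$ on $[0,T]$, and $|G|\le\gamma$ on $[t_\ld,T]$.
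\end{lemm}

\begin{proof}
Let $\psi=\omega+1/\ld$, so that $\psi(0)=\ld^{-1}-\ld^{-8}$. By \eqref{hess} and \eqref{carry}, $|\na^2p-\sH(G_\ld)|\le\ld^3$ along the central trajectory for $t\le t_\ld$. So \eqref{polar} and \eqref{rates} give, for these times,
\[
\dot\psi=\ld^7\sin(1/\ld)\sin^2\psi+O(\ld^3),\qquad \frac d{dt}\log|G|=-\ld^7\cos(1/\ld)\sin^2\psi+O(\ld^3).
\]
As long as $\psi\in[\psi(0),1]$, we have $\sin^2\psi\ge\frac12\ld^{-2}$, and hence
\[
\dot\psi=\big(1+O(\ld^{-1})\big)\ld^6\sin^2\psi,\qquad \frac d{dt}\log|G|=-\big(1+O(\ld^{-1})\big)\ld\,\dot\psi .
\]
Thus $\psi$ increases, and $\cot\psi$ decreases at the rate $(1+O(\ld^{-1}))\ld^6$ from the value $(1+O(\ld^{-1}))\ld$. So $\psi$ reaches $1$ at some time $t'\le t_\ld$, and $|G(t')|\le\ld^{56}e^{-\ld/2}$. On $[0,t']$ we have $|\omega|\le1$, so $G\cdot e<0$. On $[t',T]$ we have $|G|\le\gamma$ by \eqref{nogrowth}.
\end{proof}

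The first layer has nothing to damp it. To keep $\na^2p$ bounded below independently of $\ld$, its gradient must not point upward on $[0,T]$. To obtain \eqref{close}, it must not point downward at time $T$. So we prepare a flow that turns it through a right angle, and we stop when it is horizontal.

\begin{prop}\label{first}
There is $K\ge1$ such that the following holds for all large $\ld$. Put $k=\exp(\ld^{1/16})$. There exist $T<\eps$ and a $(K,k^4)$-controlled solution $\rho_1$ on $[0,T]$ that carries a $\ld$-layer and satisfies $\rho_1(T)+\rho_*\in H^\infty$ and
\begin{equation}\label{firstclose}
\|\rho_1(T)+\rho_*\|_{L^2\cap C^\alpha}\le\eps/2,\qquad \p_2\rho_1(T)\ge-\p_2\rho_*-\eps/2 .
\end{equation}
\end{prop}

\begin{proof}
Let $\rho^{(0)}$ be the solution with datum $-\rho_*$. Choose $T_0<\eps$ so small that $\rho^{(0)}(t)$ satisfies \eqref{firstclose} with $\eps/8$ in place of $\eps/2$ for all $t\le T_0$. We add three layers, each at a cost of at most $\eps/8$ in \eqref{firstclose}.

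In Steps 1 and 2 the vector $G_0$ and the time interval are fixed first, in such a way that $G\cdot e>0$ on the interval. Proposition \ref{add} then applies if we take $K$, then $\La$, then $k$ large enough. By \eqref{A1} and \eqref{holder}, the cost in \eqref{firstclose} is as small as we like on the whole interval. So is the error in \eqref{A3}.

{\bf Step 1.} Take $G_0=-A\nu(\pi/4)$, and choose $T_1\le T_0$ so that $G\cdot e>0$ on $[0,T_1]$. By \eqref{rates}, $-\nu(0)\cdot\sS(G_0)\nu'(0)=2^{-3/2}A$. For $A$ large, \eqref{A3} shows that the resulting solution $\rho^{(1)}$ satisfies
\begin{equation}\label{turn}
-\nu(0)\cdot(\na u^{(1)})\nu'(0)>0\qquad\text{at }(t,x)=(0,0).
\end{equation}

{\bf Step 2.} For $\vartheta\ge0$, let $\eta_\vartheta=|\eta_\vartheta|\nu(\omega_\vartheta)$ and $b_\vartheta$ be the values of $\eta$ and $b$ in \eqref{phase} along the central trajectory of $\rho^{(1)}$, with $G_0=\nu(-\vartheta)$. By \eqref{turn} and \eqref{polar}, there is $T_2\le T_1$ such that $0<\omega_0<\pi/4$ on $(0,T_2]$. By continuity we can fix a small $\vartheta>0$ such that $|\omega_\vartheta|<\pi/2$ on $[0,T_2]$ and $I(T_2)>0$, where
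\[
I(t)=\sin\vartheta\int_0^t\frac{b_\vartheta\sin\omega_\vartheta}{|\eta_\vartheta|}\,ds .
\]
Now take $G_0=-A'\nu(-\vartheta)$ with $A'\ge1$. Its wave is $G=-A'b_\vartheta\eta_\vartheta$, and $G\cdot e>0$ on $[0,T_2]$. Consider the equation
\begin{equation}\label{model}
\dot\zeta=-\big(\na u^{(1)}+\sS(G)\big)^T\zeta=-(\na u^{(1)})^T\zeta+(P_Ge\cdot\zeta)\,G,\qquad \zeta(0)=\nu(0).
\end{equation}
The determinant $|\eta_0||\eta_\vartheta|\sin(\omega_0-\omega_\vartheta)$ is constant in time, equal to $\sin\vartheta$. Hence $P_Ge\cdot\eta_0=\sin\vartheta\,\sin\omega_\vartheta/|\eta_\vartheta|$. Since $P_Ge\cdot\eta_\vartheta=0$, the solution of \eqref{model} is
\[
\zeta=\eta_0-A'I(t)\,\eta_\vartheta .
\]
As $\eta_\vartheta\cdot e<0$, we can fix $A'$ so large that $\zeta(T_2)\cdot e>0$. Let $\rho^{(2)}$ be the solution obtained by adding this layer, with $\La$ large. By \eqref{A3}, the coefficient matrix in \eqref{model} is uniformly close to the one defined by $\na u^{(2)}$ along its central trajectory. Therefore, for $\rho^{(2)}$, the wave issued from $\nu(0)$ has positive vertical component at time $T_2$.

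{\bf Step 3.} From now on $\rho^{(2)}$ is fixed. It is $(K_2,\La)$-controlled on $[0,T_2]$ for some $K_2$ and all large $\La$. For large $\ld$, the wave $G$ issued from $G_\ld$ satisfies $G(0)\cdot e<0<G(T_2)\cdot e$. Let $T$ be the first zero of $G\cdot e$. By \eqref{polar}, $T$ is bounded below independently of $\ld$.

Apply Proposition \ref{add} on $[0,T]$ with $G_0=G_\ld$, $\La=\ld^{14}$ and $k=\exp(\ld^{1/16})$. This gives a $(K,k^4)$-controlled solution $\rho_1$, where $K=2K_2+1$. Since $G(T)\cdot e=0$, \eqref{A1} and \eqref{holder} give \eqref{firstclose} for large $\ld$. Finally, \eqref{ode} gives $|G(t)-G_\ld|\le C\ld^7t_\ld=2C\ld^2$ for $t\le t_\ld$, with $C$ independent of $\ld$. With \eqref{A3}, this proves \eqref{carry}.
\end{proof}

Let $\ld_1$ be large, and let $K$, $T$ and $\rho_1$ be given by Proposition \ref{first} with $\ld=\ld_1$. Put
\[
\ld_{n+1}=\ld_n^8,\qquad k_n=\exp(\ld_n^{1/16}),\qquad \La_n=k_n^4,\qquad K_n=K+\sum_{j<n}\ld_j^{-1}\le K+1 .
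\]
Note that $k_{n+1}=\exp(\ld_n^{1/2})$. As $\ld_n\to\infty$, this exceeds every fixed power of $\La_n$, while $e^{\ld_n/2}$ exceeds every fixed power of $k_{n+1}$.

\begin{prop}\label{induct}
If $\ld_1$ is large enough, there are $(K_n,\La_n)$-controlled solutions $\rho_n$ on $[0,T]$, $n\ge1$, such that $\rho_n$ carries a $\ld_n$-layer and
\begin{gather}
\|\rho_{n+1}(t)-\rho_n(t)\|_{L^2\cap C^{\alpha'}}\le C\La_nk_{n+1}^{-(1-\alpha')/2}\qquad\text{for }t\in[0,T],\ \alpha'\in(0,1),\label{I1}\\
\|\rho_{n+1}(t)-\rho_n(t)\|_{H^N}\le2k_{n+1}^{-1}\qquad\text{for }t\in[t_{\ld_n},T].\label{I2}
\end{gather}
Here \eqref{I2} holds for all $n$ if $N=4$, and for all sufficiently large $n$ if $N>4$.
\end{prop}

\begin{proof}
Suppose $\rho_n$ has been constructed. Let $G$ be its wave issued from $G_{\ld_{n+1}}$. By Lemma \ref{damp},
\[
G\cdot e\le\gamma_n\ \text{ on }[0,T],\qquad |G|\le\gamma_n\ \text{ on }[t_{\ld_n},T],\qquad\text{where }\gamma_n=e^{K+1}\ld_n^{56}e^{-\ld_n/2}.
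\]
We apply Proposition \ref{add} with $K+1$ in place of $K$, so that its constants do not depend on $n$, and with $\La=\La_n$ and $k=k_{n+1}$. If $\ld_1$ is large, its hypotheses hold for every $n$. Let $\rho_{n+1}=\rho^\sharp$.

Since $\gamma_n+\La_n^{-1/3}\le\ld_n^{-1}$, \eqref{A1} gives $\na^2p_{n+1}\ge-K_{n+1}\mathrm{Id}$. So $\rho_{n+1}$ is $(K_{n+1},\La_{n+1})$-controlled. The bound \eqref{I1} is \eqref{holder}. The bound \eqref{I2} follows from \eqref{A4} as soon as $k_{n+1}\ge\La_n^{C_N}$ and $k_{n+1}^{N+1}\gamma_n\le1$. Both conditions hold when $\ld_n$ is large in terms of $N$.

It remains to check \eqref{carry} for $\rho_{n+1}$. Let $t\le t_{\ld_{n+1}}$. Since $t\le t_{\ld_n}$, we have $|\na\rho_n|+|\na u_n|\le3\ld_n^7$ along the central trajectory of $\rho_n$. By \eqref{ode} and \eqref{nogrowth},
\[
|G(t)-G_{\ld_{n+1}}|\le3\ld_n^7\cdot e^{K+1}\ld_{n+1}^7\cdot t_{\ld_{n+1}}=6e^{K+1}\ld_n^7\ld_{n+1}^2 .
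\]
By \eqref{A3}, the left side of \eqref{carry} for $\rho_{n+1}$ is at most $C(K)\ld_n^7\ld_{n+1}^2$. This is at most $\ld_{n+1}^3$, because $\ld_{n+1}=\ld_n^8$.
\end{proof}

We now conclude. Since $t_{\ld_n}\to0$, \eqref{I2} shows that $\rho_n-\rho_1$ converges in $C([t_0,T];H^N)$ for every $t_0>0$ and every $N$. So $\rho_\infty=\lim\rho_n$ is a smooth solution on $(0,T]$, and $\na^2p_\infty\ge-(K+1)\mathrm{Id}$. By \eqref{I1}, $\rho_\infty-\rho_1$ is bounded in $L^2\cap C^{\alpha'}$ on $(0,T]$ for every $\alpha'<1$.

Summing \eqref{I2} with $N=4$ gives
\begin{equation}\label{tail}
\|\rho_\infty(t)-\rho_n(t)\|_{H^4}\le4k_{n+1}^{-1}\qquad\text{for }t\in[t_{\ld_n},T].
\end{equation}
Take $n=1$ and $t=T$. For $\ld_1$ large, we find that $\rho_\infty(T)$ satisfies \eqref{firstclose} with $\eps$ in place of $\eps/2$. Next take $t=t_{\ld_n}$ in \eqref{tail} and use \eqref{carry}. This gives
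\[
\|\na\rho_\infty(t_{\ld_n})\|_{L^\infty}\ge\tfrac12\ld_n^7\ge t_{\ld_n}^{-7/5}\qquad\forall n\ge1 .
\]
Finally, set $\rho(t)=-\rho_\infty(T-t)$ for $t\in[0,T)$. This is a smooth solution of \eqref{IPM}, with velocity $-u_\infty(T-t)$ and pressure $-p_\infty(T-t)$. It has properties (i), (ii) and (iii), and Theorem \ref{main} is proved. \qed

\end{document}
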